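\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Cohomological Hall algebras, current algebras and integrality of motivic Donaldson-Thomas invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\M}{{\mathfrak M}}
\newcommand{\G}{{\mathsf G}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\gp}{{\mathfrak g}^{\mathrm{prim}}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\dd}{{\mathfrak d}}
\renewcommand{\H}{{\mathcal H}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\xb}{\bar{x}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\DM}{\op{DM}}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{cor}{Corollary}

\begin{document}

\maketitle

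\tableofcontents

\section{Introduction}

Kontsevich and Soibelman \cite{KS} attached to a smooth algebra with potential an associative algebra, the Cohomological Hall algebra (COHA), as a model for the algebra of BPS states. Their main result \cite[Theorem 10]{KS} is an integrality property of its generating series, called admissibility. Let $l$ be a ray on which the Euler form is symmetric, and let $\H_l^{mod}$ be the COHA of semistable representations with central charge in $l$. Admissibility says that $\H_l^{mod}$ has the same class in the Grothendieck ring as the symmetric algebra of $\gp\otimes\Q[t]$, where $\gp$ is a virtual object with finite-dimensional graded components. They ask in \cite[Section 6.2]{KS} whether the reason is that $\H_l^{mod}$ is the enveloping algebra of a Lie superalgebra of this shape. We show that this is always true after a canonical degeneration, and that the degeneration cannot be omitted.

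Much is known over $\C$. Efimov \cite{Ef} proved that the COHA of a symmetric quiver without potential is free supercommutative. Meinhardt and Reineke \cite{MR} identified the invariants for zero potential with intersection cohomology. For quivers with potential, Davison and Meinhardt \cite{DM} constructed the BPS Lie algebra $\gp$ and a Poincar\'e-Birkhoff-Witt (PBW) isomorphism between $\Sym(\gp\otimes\Q[t])$ and the critical COHA; see \cite{BDIKP,He} for extensions to more general stacks. This isomorphism becomes multiplicative on the associated graded of the perverse filtration, but that algebra is supercommutative, so the Lie bracket is lost.

Enveloping algebras have been found in the $2$-Calabi-Yau case. The COHA is an enveloping algebra for tripled quivers with the canonical cubic potential \cite[Proposition 3.7]{Da} and for symplectic surfaces \cite{DHKSV}. The work closest to ours is that of Hennecart and Jindal \cite{HJ}. They show that for $2$-Calabi-Yau categories, and for certain deformations of the cubic potential, the ``less perverse'' filtration degenerates the COHA to the enveloping algebra of a current algebra. That filtration comes from dimensional reduction, which a general potential does not admit.

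In the negative direction, the algebra computed by Franzen and Reineke \cite{FR} for the central slope of the Kronecker quiver is non-commutative, but has the size of the symmetric algebra on its lowest component. So it is not an enveloping algebra. That quiver is not symmetric. For symmetric quivers, Jindal \cite[Section 5.3]{Ji} points out that the particular subspace $\gp\otimes\Q[t]$ of \cite{DM} need not be closed under the commutator. This does not exclude other subspaces.

Our results are the following.
\begin{itemize}
\item[(i)] For every smooth algebra with potential, $\H_l^{mod}$ has a canonical multiplicative filtration $F$ with
$$\op{gr}^F\H_l^{mod}\simeq U(\gp\otimes\Q[t])\,,\qquad [t^ma,t^nb]=t^{m+n}[a,b]\,.$$
This holds over any field, and already in the triangulated category of motives, the framework suggested in \cite[Section 3.5]{KS}. The admissibility theorem is its numerical consequence (Theorems \ref{main} and \ref{potential}).
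\item[(ii)] For a symmetric quiver, the COHA is the enveloping algebra of a Lie subalgebra stable under the tautological classes if and only if $\gp$ is supported on the main diagonal (Theorem \ref{diagonal}).
\item[(iii)] There is a symmetric quiver with potential whose COHA is not the enveloping algebra of any graded Lie superalgebra (Theorem \ref{counter}).
\end{itemize}
As far as we know, (i) is new for a general potential even in Betti cohomology.

Several ideas in the proof are borrowed. The dimension estimate of Section 3.1 is the virtual smallness of \cite{MR}. The relative COHA, its approximation by framed moduli spaces and the perverse filtration come from \cite{DM}. Detecting summands by the map from costalk to stalk is the method of intersection forms of de Cataldo and Migliorini; see \cite{JMW}, and \cite{dCM,Wi} for motivic decompositions. The operator $\partial$ of Section 4.2 is used for tripled quivers in \cite{Da,HJ}. We do not use the decomposition theorem or the main results of \cite{Ef,MR,DM}.

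In Section 2 we define the COHA as a motive over the coarse moduli space and state the main theorem.

In Section 3 we compute its stalks, cut out the primitive part by an explicit correspondence, and prove the PBW isomorphism.

In Section 4 we study two filtrations and identify the current algebra.

Section 5 concerns symmetric quivers and contains (ii) and (iii). Section 6 records what remains open.

\section{COHA in the category of motives}

We fix a field $\kk$, a smooth $I$-bigraded algebra $R$ with Euler form $\chi$ as in \cite[Section 3.3]{KS}, a central charge $Z$ and a ray $l$. Let $\Lambda$ be the monoid of those $\gamma\in\Z^I_{\geqslant0}$ with $Z(\gamma)\in l\cup\{0\}$, and put $|\gamma|=\sum_i\gamma^i$. We assume that $\chi$ is symmetric on $\Lambda$, which is automatic for generic $Z$. Purely inseparable extensions change neither motives nor cohomology, so we may assume that $\kk$ is perfect.

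\subsection{Conventions on motives}

Let $\DM(S)$ be the category of motives over $S$ with rational coefficients, and let $\T=\Q(-1)[-2]$. We use the six operations, localization, purity, continuity and $h$-descent \cite{CD}, and the K\"unneth formula for direct images \cite{JY}. Direct images along maps of varieties preserve direct sums and compact objects. The formalism extends to Artin stacks, and Gysin maps satisfy functoriality, transversal base change and the excess intersection formula \cite{DJK,Kh}. Algebras are understood in the homotopy category. We recall three standard facts \cite{CD,Jin}.
\begin{itemize}
\item[(M1)] Let $\pi:Y\to S$ be proper, and let $q:Y'\to S$ be a map with $Y'$ smooth of pure dimension $n$. Then $\Hom(\pi_*\Q,q_*\Q\otimes\T^j[i])$ is $\op{CH}_{n+j}(Y\times_SY')_\Q$ for $i=0$, and vanishes for $i>0$.
\item[(M2)] On a smooth variety, $\Hom(\Q,\T^j[i])=0$ for $j>0$ and all $i$.
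\item[(M3)] Over a field, $\Hom(\T^a,\T^b)$ is $\Q$ for $a=b$ and zero otherwise, and $\Hom(\T^a,\T^b[1])=0$.
\end{itemize}
We formally adjoin an even square root $\T^{1/2}$. A motive over a field is {\bf split} if it is a direct sum of powers $\T^a$, $a\in\frac12\Z$. By (M3), extensions of split motives are split, and split motives can be identified with graded vector spaces. We place $\T^a$ in degree $2a$.

Let $x$ be a scheme-theoretic point of a variety, $i$ the inclusion of its closure, and $\dim x$ the dimension of the closure. The {\bf stalk} $\xb^*F$ and {\bf costalk} $\xb^!F$ are the pullbacks of $i^*F$ and $i^!F$ to an algebraic closure of $\kk(x)$. By transfer, passing from $\kk(x)$ to its algebraic closure is injective on morphisms with compact source. A motive with zero stalks is zero \cite[Section 4.3]{CD}. For compact $F$, Verdier duality $\mathbb D$ satisfies
\begin{equation}\label{dual}
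\xb^!\,\mathbb DF\simeq(\xb^*F)^\vee\otimes\T^{-\dim x}.
\end{equation}
If the stalk and costalk are split, we write $\op{Im}_xF$ for the image of the natural map $\xb^!F\to\xb^*F$.

\subsection{Moduli stacks and their approximations}

For $\gamma\in\Lambda$, let $\M_\gamma=\mathsf M^{ss}_\gamma/\G_\gamma$ be the stack of semistable representations. It is smooth of pure dimension $-\chi(\gamma,\gamma)$. Over an algebraically closed field, the semistable representations with class in $\Lambda$ form an abelian category $\mathcal A$, closed under extensions, whose simple objects are the stable ones.

For fixed $\gamma$ only finitely many inequalities enter the definition of stability, so we have King's moduli space $p:\M_\gamma\to X_\gamma$ \cite{Ki}. Its geometric points are the semisimple objects of $\mathcal A$. The stable locus $X^{st}_\gamma$ is smooth of dimension $d_\gamma=1-\chi(\gamma,\gamma)$, or empty, and $p$ is a $\mathbb G_m$-gerbe over it.

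Let $Y^N_\gamma$ be the moduli space of objects of class $\gamma$ equipped with $N$ vectors which together lie in no proper subobject in $\mathcal A$. This is the smooth model of \cite{ER}, a King quotient without strictly semistable points, and it exists in any characteristic. It is smooth of dimension $N|\gamma|-\chi(\gamma,\gamma)$, and the map $\pi_N:Y^N_\gamma\to X_\gamma$ is projective. If $\mathcal E$ is the tautological bundle of rank $|\gamma|$ on $\M_\gamma$, then $Y^N_\gamma$ is open in the total space of $\mathcal E^{\oplus N}$. The complement has codimension at least $N-|\gamma|$ in each fibre.

The map $\oplus:X_\gamma\times X_\delta\to X_{\gamma+\delta}$ is finite. Indeed, it is quasi-finite by the Jordan-H\"older theorem. For large $N$ its source is covered by $Y^N_\gamma\times Y^N_\delta$. This product is a union of components of the fixed locus of $\mathbb G_m$ acting on $Y^{2N}_{\gamma+\delta}$ by rescaling the last $N$ vectors, so it is proper over $X_{\gamma+\delta}$.

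\begin{lmm}\label{approx}
There is a decomposition $p_*\Q\simeq\bigoplus_{N\geqslant1}K_N$ in which the restriction $p_*\Q\to\pi_{N*}\Q$ is the projection to $K_1\oplus\dots\oplus K_N$. For compact $C$ one has $\Hom(C,K_N)=0$ for $N\gg0$. The formation of $p_*\Q$ commutes with stalks and external products.
\end{lmm}

{\it Proof.} We start with an observation. Let $\mathcal Y$ be a quotient stack over a variety $S$. Let $\mathcal U$ be open in a vector bundle over $\mathcal Y$, with complement of codimension at least $c$ in each fibre. For compact $C\in\DM(S)$, the map between the direct images of $\Q_{\mathcal Y}$ and $\Q_{\mathcal U}$ is bijective on all $\Hom(C[i],-)$ once $c$ exceeds a bound depending only on $C$. To see this, take for $C$ a twist of the motive of a smooth $S$-scheme. The claim is then that motivic cohomology with supports in the complement vanishes in weights less than $c$. By $h$-descent and alterations we may assume that the base is a smooth scheme. There it follows from purity and (M2), after stratifying the complement.

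The locus in $Y^{N+1}_\gamma$ where the first $N$ vectors generate is a vector bundle over $Y^N_\gamma$. Restriction to it gives a map $\pi_{N+1*}\Q\to\pi_{N*}\Q$. Its fibre is an iterated extension of motives $q_*\Q\otimes\T^j$, with $q$ running over smooth strata of the complement. By (M1) the map has a section. Thus $\pi_{N*}\Q=K_1\oplus\dots\oplus K_N$, compatibly in $N$. By the observation, both maps
$$p_*\Q\longrightarrow\textstyle\prod_NK_N\longleftarrow\bigoplus_NK_N$$
are bijective on morphisms from compact objects, and so are isomorphisms. The observation also applies over a geometric point and to products of stacks. The last assertion therefore follows from the same assertion for the proper maps $\pi_N$. $\blacksquare$

The same proof applies to $\mathrm B\mathbb G_m$, and to stacks of flags of subobjects, approximated by pulling back $Y^N_\gamma$.

For $\gamma\neq0$ we put $t=c_1(\mathcal E)/|\gamma|$. Over $X^{st}_\gamma$ the geometric fibres of $\pi_N$ are projective spaces with hyperplane class $t$. Checking on stalks, we get
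\begin{equation}\label{gerbe}
(t^n)_{n\geqslant0}:\ \textstyle\bigoplus_{n\geqslant0}\T^n\stackrel{\sim}{\longrightarrow}p_*\Q\qquad\text{over }X^{st}_\gamma\,.
\end{equation}

\subsection{Multiplication}

The category $\prod_{\gamma\in\Lambda}\DM(X_\gamma)$ has the tensor product $F\odot G=\oplus_*(F\boxtimes G)$. We multiply its commutativity constraint in bidegree $(\gamma,\delta)$ by $(-1)^{\chi(\gamma,\delta)}$. Commutators, Lie algebras and symmetric powers refer to this constraint. Put
$$A_\gamma=p_*\Q\otimes\T^{\chi(\gamma,\gamma)/2},\qquad A=(A_\gamma)_{\gamma\in\Lambda}\,,\qquad A_+=(A_\gamma)_{\gamma\neq0}\,.$$
The stack $\M_{\gamma,\delta}$ of extensions is a vector bundle stack of relative dimension $-\chi(\gamma,\delta)$ over $\M_\gamma\times\M_\delta$. The map $\M_{\gamma,\delta}\to\M_{\gamma+\delta}$ is representable and projective. Pullback along the first map, followed by the Gysin map of the second, defines a product $A\odot A\to A$. It is associative by functoriality and base change, as in \cite[Section 2.3]{KS}.

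\subsection{Statement of the main theorem}

For a Lie algebra $\g$ let $\g[t]=\bigoplus_{n\geqslant0}\g\otimes\T^n$ be its current algebra, with bracket $[t^ma,t^nb]=t^{m+n}[a,b]$. In our tensor category the enveloping algebra $U(\h)$ of a Lie algebra exists, and symmetrization $\Sym\h\to U(\h)$ is an isomorphism \cite[Section 1.3.7]{DMo}.

\begin{thm}\label{main}
There is a canonical direct summand $\g\subset A_+$, closed under the commutator, with the following properties.
\begin{itemize}
\item[a)] The motive $\g_\gamma\otimes\T^{-1/2}$ is Verdier self-dual, and is a twist of a direct summand of $\pi_{1*}\Q$.
\item[b)] The maps $t^n:\g\otimes\T^n\to A$ and the symmetrized product define an isomorphism $\Phi:\Sym(\g[t])\to A$.
\item[c)] Let $F_n\subset A$ be the image of the part of total degree at most $n$ in $t$. Then $F_m\cdot F_n\subset F_{m+n}$, and there is an isomorphism of algebras
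$$U(\g[t])\stackrel{\sim}{\longrightarrow}\op{gr}^FA\,.$$
\end{itemize}
\end{thm}

The proof occupies Sections 3 and 4.

Now let $W\in R/[R,R]$ be a potential. Its trace is a map of monoids $W:\bigsqcup_\gamma X_\gamma\to\mathbb A^1$. By the K\"unneth formula, $W_*$ is a tensor functor to $\Lambda$-graded objects of $\DM(\mathbb A^1)$ with additive convolution.

The Hodge and \'etale realizations commute with the six operations \cite{Tu,CD2}. Hence the exponential cohomology theories of \cite[Sections 4.5, 4.6]{KS} are tensor functors on $\DM(\mathbb A^1)$, which we apply termwise to infinite sums. By Lemma \ref{approx} they take $W_*A$ to $\H_l^{mod}$. Here $\H_l^{mod}$ carries the sign-twisted product $\star$ of \cite[Section 2.6]{KS}. That twist, together with the change of parity by $\chi(\gamma,\gamma)$, converts our sign rule into the usual one for superalgebras.

For $\kk=\C$ one can instead realize $A$ in mixed Hodge modules and take the cohomology of the vanishing cycles of $W$. This is also a tensor functor, and it gives the critical COHA \cite{DM}. Applying these functors to Theorem \ref{main} we obtain the following.

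\begin{thm}\label{potential}
Let $W$ be any potential. Let $\H_l^{mod}$ be taken in exponential mixed Hodge structures ($\kk\subset\C$), in exponential \'etale cohomology (any $\kk$), or in critical cohomology ($\kk=\C$). Then $\H_l^{mod}$ contains a canonical Lie superalgebra $\gp$ with finite-dimensional components $\gp_\gamma$, and has a canonical multiplicative filtration by direct summands such that
$$\op{gr}^F\H_l^{mod}\simeq U(\gp[t])\,.$$
In particular, the motivic DT-invariant $\Omega^{mot}(\gamma)$ is the class of $\gp_\gamma$.
\end{thm}

Let us recover \cite[Theorem 10]{KS}, the quantum admissibility of the DT-series of any sector $V$ for any central charge $Z$. Fix $N$. Choose a generic $Z'$ so close to $Z$ that all strict inequalities between arguments of classes with $|\gamma|\leqslant N$ persist. In these degrees the Harder-Narasimhan filtration for $Z'$ refines the one for $Z$. So, up to degree $N$, the series of $V$ is a clockwise product of series of $Z'$-rays. Each factor is admissible by Theorem \ref{potential}, and such products are quantum admissible by \cite[Proposition 9]{KS}.

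\section{Stalks and the PBW isomorphism}

\subsection{Fibres over the moduli space}

Let $x\in X_\gamma$, $\gamma\neq0$. Over an algebraic closure of $\kk(x)$ it corresponds to an object $E=\bigoplus_iE_i^{\oplus\mu_i}$ with distinct stable $E_i$. Put $n=n(x)=\sum\mu_i$, and let $\gamma_1,\dots,\gamma_n$ be the classes of the stable summands, with multiplicity. Since $x$ lies in the image of $\prod_jX^{st}_{\gamma_j}$, we have $\dim x\leqslant\sum_jd_{\gamma_j}$. We call $x$ {\bf special} if equality holds.

The geometric fibre $\M_{\xb}$ of $p$ is covered by the stacks of Jordan-H\"older flags, which are representable over it. Each is an iterated vector bundle stack over $\mathrm B\mathbb G_m^n$, of total dimension $-n-\sum_{i<j}\chi(\gamma_i,\gamma_j)$. Since $\chi$ is symmetric, we get
\begin{equation}\label{small}
\dim x+2\dim\M_{\xb}\leqslant-\chi(\gamma,\gamma)-n(x)\,.
\end{equation}

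Let $Q_x$ be the quiver with vertices $E_i$ and $\dim\op{Ext}^1(E_i,E_j)$ arrows from $E_i$ to $E_j$. Its Euler form is the restriction of $\chi$, so it is symmetric. Let $\mathsf N_\mu$ be its variety of nilpotent representations of dimension $\mu$, and let $\G_\mu=\prod_i\op{GL}(\mu_i)$.

The Serre subcategory of $\mathcal A$ generated by the $E_i$ is a hereditary length category. It is therefore equivalent to the category of nilpotent representations of $Q_x$ \cite{Ga}. The exact functor from the latter category to $R$-modules is given by tensoring with a bimodule which is finitely generated and projective over the completed path algebra. Thus it sends $(V_i)$ to a representation on $\bigoplus_iE_i\otimes V_i$ depending polynomially on the arrows. This gives a morphism $\mathsf N_\mu/\G_\mu\to\M_{\xb}$.

\begin{lmm}\label{fibre}
The stalk $\xb^*\pi_{N*}\Q$ is split, in degrees at most $2\dim\pi_N^{-1}(\xb)$.
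\end{lmm}

{\it Proof.} Let $J$ be the radical of the completed path algebra of $Q_x$, and let $L$ be the projective module with $N\dim E_i$ generators at the vertex $i$. The submodules $K\subset L$ with nilpotent quotient of dimension $\mu$ form a projective variety. The functor above maps it bijectively onto $\pi_N^{-1}(\xb)$. This map is a universal homeomorphism, so the two varieties have the same motive.

Stratify by the dimension vectors of $L/K_s$, where $K_s=K+J^sL$. Given $K_0=L,\dots,K_s$, the next term is any subspace, graded by vertices and of the prescribed codimension, such that
$$JK_s\subset K_{s+1}\subset K_s\,,\qquad K_{s+1}+JK_{s-1}=K_s\,.$$
The last condition is omitted for $s=0$. The module $K_s$ is projective, so the dimension vector of $K_s/JK_s$ is determined by that of $L/K_s$. Hence the dimension vector of its subspace $JK_{s-1}/JK_s$ is also constant on the stratum. The choices of $K_{s+1}$ therefore form an affine bundle over a product of Grassmann bundles. So each stratum has a split motive with compact support, in degrees at most twice its dimension. We conclude by localization and (M3). $\blacksquare$

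\subsection{Stalks and costalks of the algebra}

\begin{lmm}\label{stalk}
The stalks and costalks of $A$ are split. Moreover:
\begin{itemize}
\item[a)] Up to a shift, $\xb^*A$ is the ring of symmetric polynomials $H^\bullet(\mathrm B\G_\mu)$. On stalks the product is the shuffle product of the quiver $Q_x$ from \cite[Theorem 2]{KS}. In particular, the commutator $A\odot A\to A$ vanishes on all stalks.
\item[b)] For $n=n(x)$, the product $\xb^!(A_+^{\odot n})\to\xb^!A$ is surjective.
\end{itemize}
\end{lmm}

{\it Proof.} Splitness follows from Lemmas \ref{approx} and \ref{fibre} and from \eqref{dual}, since $\pi_{N*}\Q$ is self-dual up to a twist.

a) The degree $2j$ part of $\xb^*p_*\Q$ is the motivic cohomology $H^{2j,j}$ of $\pi_N^{-1}(\xb)$ for large $N$. The variety of submodules $K$ above is open in a vector bundle over $\mathsf N_\mu/\G_\mu$. By the observation in the proof of Lemma \ref{approx}, our group is $H^{2j,j}(\mathsf N_\mu/\G_\mu)$. As $\mathsf N_\mu$ is a cone, restriction to the origin identifies it with $\op{CH}^j(\mathrm B\G_\mu)_\Q$.

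We can therefore compute the product after base change to $\mathrm B\G_\mu=\mathrm B\op{Aut}E$. The scheme of subobjects $E'\subset E$ is a disjoint union of products of Grassmannians $\prod_i\op{Gr}(\mu_i',\mu_i)$. It is smooth, because its tangent space $\Hom(E',E/E')$ has the dimension of this product. The excess bundle is $\op{Ext}^1(E',E/E')$. So the product of $f'$ and $f''$ is the integral over the Grassmannians of $f'f''$ times the Euler class of this bundle. This is the shuffle formula. Since $Q_x$ is symmetric, the formula is commutative up to the sign $(-1)^\chi$.

b) By base change, $\xb^!\pi_{N*}\Q$ is the total rational Chow group of $\pi_N^{-1}(\xb)$. Hence $\xb^!A$ is the total equivariant Chow group of $\M_{\xb}$. In the same way $\xb^!(A_+^{\odot n})$ is the Chow group of the stack of Jordan-H\"older flags, and the product is the pushforward. A proper surjection is surjective on rational Chow groups. $\blacksquare$

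\subsection{Construction of the primitive motive}

Fix $\gamma\neq0$, and put $r=|\gamma|-1$ and $\Pi=\pi_{1*}\Q$. By \eqref{small}, a point of $Y^1_\gamma\times_{X_\gamma}Y^N_\gamma$ lying over $x$ has dimension at most
$$\dim x+2\dim\M_{\xb}+(N+1)|\gamma|\leqslant\dim Y^N_\gamma+r+1-n(x)\,.$$
This is less than $\dim Y^N_\gamma+r$ unless $x$ is stable. By (M1), restriction to $X^{st}_\gamma$ is bijective on $\Hom(\Pi,\pi_{N*}\Q\otimes\T^r)$ for all $N$. By Lemma \ref{approx}, the same holds for $\Hom(\Pi,p_*\Q\otimes\T^r)$.

Over $X^{st}_\gamma$ the fibres of $\pi_1$ are $r$-dimensional projective spaces. There we have the composite $\Pi\to\T^r\to p_*\Q\otimes\T^r$ of the trace and the unit. It extends uniquely to a morphism
$$\tilde\zeta:\Pi\to p_*\Q\otimes\T^r$$
over $X_\gamma$. Let $\zeta:\Pi\to\Pi\otimes\T^r$ be its composite with the restriction $p_*\Q\to\Pi$. Then
$$\zeta\,t^r\zeta=\zeta\,,$$
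because this can be checked over $X^{st}_\gamma$, where $t^r$ has integral $1$ along the fibres. So $t^r\zeta$ and $\zeta t^r$ are idempotents of $\Pi$ and $\Pi\otimes\T^r$ with isomorphic images. Let $B\subset\Pi$ be the image of the first.

\begin{dfn}
We put $\g_\gamma=B\otimes\T^{\chi(\gamma,\gamma)/2-r}$, and map it to $A_\gamma$ by $\tilde\zeta$.
\end{dfn}

Over $X^{st}_\gamma$ we have $B\simeq\T^r$. By \eqref{gerbe}, the map $\g[t]\to A_+$ is an isomorphism over the stable loci.

Under $\mathbb D\Pi\simeq\Pi\otimes\T^{-\dim Y^1_\gamma}$, both $t$ and $\zeta$ are their own transposes. For $\zeta$ it is enough to check this over $X^{st}_\gamma$, where duality exchanges trace and unit. So duality exchanges our two idempotents, and $\mathbb DB\simeq B\otimes\T^{-r-\dim Y^1_\gamma}$. This says that $\mathcal P:=\g\otimes\T^{-1/2}$ is self-dual, which proves Theorem \ref{main}a).

\begin{dfn}
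A compact motive $F$ is {\bf of IC type} if, for every $x$, the motives $\xb^*F$ and $\xb^!F$ are split and lie in degrees $\leqslant-\dim x$ and $\geqslant-\dim x$ respectively, and $\xb^!F\to\xb^*F$ is bijective in degree $-\dim x$.
\end{dfn}

This property passes to direct summands.

\begin{lmm}\label{ic}
The components of $\mathcal P^{\odot k}$ are of IC type. One has $\op{Im}_x(\mathcal P^{\odot k})=0$ unless $x$ is special and $k=n(x)$. In that case $\xb^!\mathcal P^{\odot k}\simeq\xb^*\mathcal P^{\odot k}$.
\end{lmm}

{\it Proof.} By Lemma \ref{fibre} and \eqref{small}, the stalk of $\mathcal P$ at a point $y$ lies in degrees at most $1-n(y)-\dim y$. Over $X^{st}_\gamma$ it lies in degree $-d_\gamma$. Thus it lies in degrees less than $-\dim y$, unless $y$ is a generic point of the stable locus.

A point $y$ of a product, with projections $y_j$, satisfies $\dim y\leqslant\sum\dim y_j$. So the stalk of $\mathcal P^{\boxtimes k}$ at $y$ lies in degrees less than $-\dim y$, unless $y$ is a generic point of a product of stable loci. By self-duality and \eqref{dual}, the costalk lies in degrees greater than $-\dim y$, with the same exception. At the exceptional points stalk and costalk coincide and lie in degree $-\dim y$.

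The finite map $\oplus$ preserves dimensions of points, and $\oplus_*$ sums stalks and costalks over the fibre. An exceptional point lies over $x$ exactly when $k=n(x)$ and $x$ is special. In that case all points over $x$ are exceptional. $\blacksquare$

\subsection{Proof of the PBW isomorphism}

Put $S=\Sym(\g[t])$. We first show that $\Phi$ induces a bijection
\begin{equation}\label{images}
\op{Im}_xS\stackrel{\sim}{\longrightarrow}\op{Im}_xA
\end{equation}
for every $x$. Let $n=n(x)$. In a decomposition of $E$ into $n$ non-zero summands, all summands are stable. So $\g[t]^{\odot n}\to A_+^{\odot n}$ is an isomorphism near $x$. By Lemma \ref{stalk}b), $\op{Im}_xA$ is the image of $\op{Im}_x(\g[t]^{\odot n})$. If $x$ is not special, both sides of \eqref{images} vanish by Lemma \ref{ic}.

Let $x$ be special, and let $V=\bigoplus_i\Q[t]e_i$ be the sum of the stalks of $\g[t]$ at the points $E_i$. By Lemma \ref{ic}, $\op{Im}_x(\g[t]^{\odot n})$ and $\op{Im}_xS$ are the parts of multidegree $\mu$ in $V^{\otimes n}$ and $\Sym^nV$. The product on stalks is commutative, so \eqref{images} is surjective. For $i_1\leqslant\dots\leqslant i_n$, the shuffle product of $f_1e_{i_1},\dots,f_ne_{i_n}$ is
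$$\prod_{a<b}(z_b-z_a)^{-\chi(E_{i_a},E_{i_b})}\sum_{\sigma}\ \prod_i\op{sgn}(\sigma_i)^{\chi(E_i,E_i)}\ f_1(z_{\sigma(1)})\cdots f_n(z_{\sigma(n)})\,,$$
where $\sigma=(\sigma_i)$ runs over the Weyl group of $\G_\mu$. This is a fixed non-zero function times the symmetrization for our sign rule. So \eqref{images} is injective.

Suppose that the cone $C$ of $\Phi_\gamma$ is non-zero, and choose $x$ of maximal dimension with $\xb^*C\neq0$. Then $C$ vanishes on the punctured local scheme at $x$, so $\xb^!C\simeq\xb^*C$. This gives a distinguished triangle, and by (M3) an exact sequence of graded vector spaces
$$0\to\xb^!S\to\xb^!A\oplus\xb^*S\to\xb^*A\to0\,.$$
Thus $\xb^*A$ is spanned by $\op{Im}_xA$ and the image of $\xb^*\Phi$, and the kernel of $\xb^*\Phi$ lies in $\op{Im}_xS$. By \eqref{images}, $\xb^*\Phi$ is bijective, contrary to the choice of $x$. This proves Theorem \ref{main}b). $\blacksquare$

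\section{Two filtrations and the current algebra}

\subsection{The perverse filtration}

The next lemma replaces the perverse $t$-structure, which is not known to exist on motives.

\begin{lmm}\label{vanish}
Let $F,G$ be of IC type, and let $\phi:F\to G\otimes\T^j$. Then $\phi=0$ if $j>0$. The same holds if $j=0$ and $\xb^*\phi$ vanishes in degree $-\dim x$ for every $x$.
\end{lmm}

{\it Proof.} Choose a minimal closed subset $i:D\to X_\gamma$ such that $\phi$ comes from a morphism $\phi':i^*F\to i^!G\otimes\T^j$. Suppose that $D\neq\emptyset$, and let $x$ be a generic point of $D$. The induced map $\xb^*F\to\xb^!G\otimes\T^j$ is zero. For $j>0$ this holds for degree reasons. For $j=0$ the map is concentrated in degree $-\dim x$, where it coincides with $\xb^*\phi$. By continuity, $\phi'$ vanishes on a neighbourhood $D'$ of $x$ in $D$. By localization, $\phi$ then comes from $D-D'$, contradicting minimality. $\blacksquare$

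Let $A^{k,n}\subset A$ be the image of the part of $\Sym^k(\g[t])$ of degree $n$ in $t$. By Lemma \ref{ic}, its components are motives of IC type twisted by $\T^{k/2+n}$. We give it {\bf perverse degree} $k+2n$. The same description applies to tensor products of the $A^{k,n}$, with degrees added. We have two filtrations:
$$P_s=\bigoplus_{k+2n\leqslant s}A^{k,n}\,,\qquad F_s=\bigoplus_{n\leqslant s}\bigoplus_kA^{k,n}\,.$$
By Lemma \ref{vanish}, no morphism raises the perverse degree, and a morphism with zero stalks strictly lowers it. So Lemma \ref{stalk}a) gives
\begin{equation}\label{perv}
P_s\cdot P_{s'}\subset P_{s+s'}\,,\qquad[P_s,P_{s'}]\subset P_{s+s'-1}\,.
\end{equation}
All the subobjects here are direct summands, and an inclusion means that the morphism factors through the summand.

\subsection{End of the proof of Theorem \ref{main}}

By \eqref{perv}, the commutator $[t^m\g,t^n\g]$ lies in the sum of the $A^{k,n'}$ with $k\geqslant1$ and $k+2n'\leqslant2(m+n)+1$. This forces $n'\leqslant m+n$, with equality only for $k=1$. Hence
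\begin{equation}\label{bracket}
[t^m\g,t^n\g]\subset t^{m+n}\g\oplus F_{m+n-1}\,.
\end{equation}
In particular, $[\g,\g]\subset\g$.

We claim that every ordered product $t^{n_1}\g\cdots t^{n_k}\g$ lies in $F_n$, where $n=\sum n_j$. We use induction on $n$, and for fixed $n$ on $k$. By \eqref{bracket}, exchanging two adjacent factors changes the product by a product of $k-1$ factors of total degree $n$, and by products of smaller total degree. These lie in $F_n$ by induction. So modulo $F_n$ the product equals its symmetrization, which lies in $A^{k,n}$. The claim follows, and with it $F_m\cdot F_n\subset F_{m+n}$.

By \eqref{bracket}, the object $\bigoplus_nt^n\g$ is a Lie subalgebra of $\op{gr}^FA$. The induced map from its enveloping algebra to $\op{gr}^FA$ is an isomorphism, because its composite with symmetrization is $\op{gr}\Phi$.

It remains to identify the bracket. The stack $\mathrm B\mathbb G_m$ acts on $\M_\gamma$ over $X_\gamma$ by tensoring with a line. Pullback along the action gives a map
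$$A\longrightarrow A\otimes\textstyle\bigoplus_{n\geqslant0}\T^n\,.$$
This is a homomorphism of algebras, since both maps out of $\M_{\gamma,\delta}$ are equivariant and Gysin maps commute with smooth base change. So its linear term $\partial:A\to A\otimes\T$ is a derivation. The bundle $\mathcal E$ has weight one and rank $|\gamma|$, hence $\partial t-t\partial=1$ on $A_+$. Also $\partial\g=0$ by Lemma \ref{vanish}, because $A_+\otimes\T$ has perverse degrees at least $3$. Thus $\partial$ acts on $\g[t]$ as $d/dt$, and it lowers the filtration $F$ by one.

Let $b_{m,n}:\g\odot\g\to\g$ be the component of \eqref{bracket} in $t^{m+n}\g$. Applying $\partial$ we obtain
$$(m+n)\,b_{m,n}=m\,b_{m-1,n}+n\,b_{m,n-1}\,.$$
By induction, $b_{m,n}=b_{0,0}$ for all $m,n$. This completes the proof of Theorem \ref{main}. $\blacksquare$

\section{Symmetric quivers}

In this section $\kk=\C$, and $R$ is the path algebra of a quiver $Q$ with $a_{ij}=a_{ji}$ arrows from $i$ to $j$. We write $\H$ for $\H_l^{mod}$ in rapid decay cohomology with rational coefficients. The filtration $P$ and the derivation $\partial$ pass to $\H$.

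\subsection{Classes supported on the main diagonal}

The space $\H_\gamma$ is a finitely generated module over the ring $S_\gamma=H^\bullet(\mathrm B\G_\gamma)$ of symmetric polynomials in variables $z_{i,\alpha}$ \cite[Section 6.3]{KS}. By the projection formula, the product $\H_\gamma\otimes\H_\delta\to\H_{\gamma+\delta}$ is $S_{\gamma+\delta}$-linear. We denote the variables of the two factors by $z'$ and $z''$.

\begin{lmm}\label{local}
The supercommutator $\H_\gamma\otimes\H_\delta\to\H_{\gamma+\delta}$ vanishes on all multiples of $e_Q=\prod_{i,\alpha,j,\beta}(z''_{j,\beta}-z'_{i,\alpha})^{a_{ij}}$.
\end{lmm}

{\it Proof.} Let $\mathsf M_+,\mathsf M_-,\mathsf M_0\subset\mathsf M^{ss}_{\gamma+\delta}$ be the block upper triangular, lower triangular and diagonal representations. Their Gysin maps $j_+,j_-,j_0$ send $\H_\gamma\otimes\H_\delta$ to
$$H^\bullet_{\G_\gamma\times\G_\delta}(\mathsf M^{ss}_{\gamma+\delta},W)=\H_{\gamma+\delta}\otimes_{S_{\gamma+\delta}}(S_\gamma\otimes S_\delta)\,.$$
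Since $Q$ is symmetric, $\mathsf M_-$ and $\mathsf M_+$ are vector bundles over $\mathsf M_0$ with Euler classes $e_Q$ and $(-1)^ae_Q$, where $a=\sum a_{ij}\gamma^i\delta^j$. Therefore
$$j_-(e_Qf)=j_0(f)=(-1)^aj_+(e_Qf)\,.$$
The products in the two orders are obtained from $j_+$ and $j_-$ by integrating over the two opposite Grassmannians. By the fixed point formula these integrals differ by the sign $(-1)^{\sum\gamma^i\delta^i}$. The total sign is $(-1)^{\chi(\gamma,\delta)}$, as required. $\blacksquare$

\begin{cor}
Suppose that $Z$ maps all vertices to $l$. Suppose also that $W$ is supported on a symmetric subquiver $Q'$ with at most $a_{ij}/2$ arrows from $i$ to $j$, for all $i,j$. Then $\H$ is the free supercommutative algebra on $\gp[t]$.
\end{cor}

{\it Proof.} The algebras of $Q$ and $Q'$ have the same components up to shift. The commutator for $Q$ is, up to sign, that for $Q'$ preceded by multiplication by $e_Q/e_{Q'}$. This factor is a multiple of $e_{Q'}$, so the commutator vanishes. Now apply Theorem \ref{main}b). $\blacksquare$

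For $\gamma\neq0$, let $\Delta_\gamma\subset\op{Spec}S_\gamma$ be the {\bf main diagonal}, the line on which all the variables are equal. Let $\dd_\gamma\subset\H_\gamma$ consist of the elements killed by a power of the ideal of $\Delta_\gamma$.

\begin{thm}\label{diagonal}
The space $\dd=\bigoplus_\gamma\dd_\gamma$ is a Lie subalgebra of $\H$. As a vector space it equals $(\dd\cap\gp)[t]$, and $U(\dd)$ embeds into $\H$. The following are equivalent:
\begin{itemize}
\item[a)] $\H=U(\h)$ for a bigraded Lie subalgebra $\h$ whose components $\h_\gamma$ are $S_\gamma$-submodules;
\item[b)] $\gp\subset\dd$.
\end{itemize}
In this case $\h=\dd$.
\end{thm}

{\it Proof.} On $\Delta_\gamma\times\Delta_\delta$ the polynomial $e_Q$ is a power of the difference of the two coordinates. So the quotient of $\dd_\gamma\otimes\dd_\delta$ by the multiples of $e_Q$ is supported over $\Delta_{\gamma+\delta}$. By Lemma \ref{local}, $\dd$ is a Lie subalgebra.

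A polynomial $f\in S_\gamma$ of degree $j$ acts through a morphism $A_\gamma\otimes\T^j\to A_\gamma$. By Lemma \ref{vanish} it maps $P_s$ to $P_{s+2j}$, so $\op{gr}^P\H_\gamma$ is a graded $S_\gamma$-module. On stalks at stable points, $f$ acts as $f(t,\dots,t)$. At any other point $x$, the stalk of $\mathcal P$ vanishes in degree $-\dim x$. By Lemma \ref{vanish} again, $f$ acts on $\gp_\gamma[t]\subset\op{gr}^P\H_\gamma$ as $f(t,\dots,t)$.

Consequently the summand $\Sym^k(\gp[t])_\gamma$ of $\op{gr}^P\H_\gamma$ embeds into a sum of free $\Q[t_1,\dots,t_k]$-modules. On each of them $S_\gamma$ acts by setting the variables in $k$ non-empty blocks equal to $t_1,\dots,t_k$. For $k\geqslant2$ such a module has no non-zero element supported on $\Delta_\gamma$. Thus the leading term in $\op{gr}^P\H$ of any non-zero $h\in\dd_\gamma$ has the form $t^na$ with $a\in\gp_\gamma$. If $n>0$, then $\partial h$ has leading term $nt^{n-1}a\neq0$. So $\dd\cap\ker\partial\subset\gp$.

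We have $\partial(fh)=(\partial f)h+f\,\partial h$, where $\partial f$ is the derivative of $f$ along simultaneous translation of all variables. Hence $\partial$ does not enlarge supports, and it preserves $\dd$. Since $\partial$ is locally nilpotent and $\partial t-t\partial=1$, we get $\dd=(\dd\cap\ker\partial)[t]=(\dd\cap\gp)[t]$. Theorem \ref{main}b) now shows that $U(\dd)$ embeds into $\H$, and that b) implies a).

Assume a). Comparing the PBW decompositions by induction on $\gamma$, we see that $\h_\gamma$ and $\gp_\gamma[t]$ have the same graded dimension. So $\h_\gamma$ lies in the largest submodule of $\H_\gamma$ of Krull dimension at most one. That submodule is graded and $\partial$-stable. Its support is therefore invariant under scaling and translation, and so lies in $\Delta_\gamma$. Thus $\h\subset\dd\subset\gp[t]$, and equality holds by dimension. $\blacksquare$

\subsection{Example: a COHA which is not an enveloping algebra}

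Let $Q$ have vertices $0,1,2,3$, with three loops at each vertex and two arrows in each direction between any two distinct vertices. Then
$$\chi(\gamma,\delta)=-2|\gamma||\delta|\,.$$
This form is even, so no sign twist is needed. It depends only on the total dimensions. Hence the path algebra can also be regarded as a smooth algebra for which $I$ is a single point, and then every central charge is generic. We take all representations to be semistable.

Let $a,a':2\to3$ and $b,b':3\to2$ be the arrows between $2$ and $3$, and let $\omega$ be a loop at $3$. Let $\bar a,\bar a',\bar b,\bar b',\bar\omega$ be their images under the symmetry $i\mapsto3-i$ of $Q$. Put
$$W=\omega ab+a'b'+\bar\omega\bar a\bar b+\bar a'\bar b'\,.$$

\begin{thm}\label{counter}
The algebra $\H$ of this quiver with potential, graded by total dimension, is not isomorphic to the enveloping algebra of any graded Lie superalgebra.
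\end{thm}

{\it Proof.} We only use dimension vectors with entries $0$ and $1$. We write $\H_{\{2,3\}}$ for the component supported on the vertices $2,3$, and similarly for the others. Then $\H_{\{i\}}=\Q[z_i]$, with unit class $1_i$, and $\H_{\{1,2\}}=\Q[z_1,z_2]$. The product $\H_{\{1\}}\otimes\H_{\{2\}}\to\H_{\{1,2\}}$, in either order, is multiplication by $(z_1-z_2)^2$.

First we show that the annihilator of
$$c=1_2\cdot1_3-1_3\cdot1_2\in\H_{\{2,3\}}$$
in $\Q[z_2,z_3]$ is generated by $w=z_3-z_2$. Write $\langle a,b'\rangle$ for the Gysin class of the subspace $a=b'=0$, and similarly for other coordinate subspaces on which $W$ vanishes. Thus $c=\langle a,a'\rangle-\langle b,b'\rangle$. The coordinates $a,a'$ have weight $w$, and $b,b'$ have weight $-w$. Hence
$$-w\langle a,a'\rangle=\langle a,a',b'\rangle=w\langle a,b'\rangle\,,\qquad-w\langle a,b'\rangle=\langle a,b,b'\rangle=w\langle b,b'\rangle\,.$$
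The first identity already holds on the subspace $a=0$. There $W=a'b'$, and the cohomology is free of rank one over $\Q[z_2,z_3]$. So we can cancel $w$ and get $\langle a,a'\rangle=-\langle a,b'\rangle$. Therefore $c=-\langle a,b'\rangle-\langle b,b'\rangle$, and the second identity gives $wc=0$.

The potential is linear in $\omega$ and $a'$. By \cite[Proposition 6]{KS}, $\H_{\{2,3\}}$ is, up to shift, the equivariant Borel-Moore homology of the curve $\{ab=0,\ b'=0\}$. The classes $\langle a,b'\rangle$ and $\langle b,b'\rangle$ are the fundamental classes of its two components, so $c\neq0$. The diagonal torus acts trivially, so $\H_{\{2,3\}}=N\otimes\Q[z_2]$ for a $\Q[w]$-module $N$ containing $c$. Thus the annihilator of $c$ is exactly $(w)$.

We have $\H_{\{1,2,3\}}=\Q[z_1]\otimes\H_{\{2,3\}}$. For $f\in\H_{\{1,2\}}$ and $g\in\H_{\{3\}}$, the arrows between $1$ and $3$ contribute the Euler class $(z_1-z_3)^2$ to the product in both orders. So
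\begin{equation}\label{comm}
[f,g]=f(z_1,z_2)\,g(z_3)\,(z_1-z_3)^2\,c\,.
\end{equation}
In particular, $[z_2f,1_3]=[f,z_3]$.

Now suppose that $\H=U(\h)$ with $\h=\bigoplus_{n\geqslant1}\h_n$, and identify $\H$ with $\Sym\h$ by symmetrization. Then $\h_1=\bigoplus_i\H_{\{i\}}$, which is purely even. The part of $\H$ of total dimension two is $\h_2\oplus\Sym^2\h_1$. So for $f\in\H_{\{1,2\}}$ there is a unique $s(f)\in\Sym^2\h_1$ with $f-s(f)\in\h_2$. Let $s_0(f)$ be the component of $s(f)$ in $\H_{\{1,2\}}$. Then $s_0$ is a linear projection of $\Q[z_1,z_2]$ onto the ideal generated by $(z_1-z_2)^2$.

Since $[z_2f,1_3]=[f,z_3]$, we have
$$[s(z_2f),1_3]-[s(f),z_3]=[f-s(f),z_3]-[z_2f-s(z_2f),1_3]\,.$$
The right side lies in $\h$. The left side lies in $\Sym^2\h$, because the adjoint action preserves symmetric powers. So both sides vanish. By \eqref{comm}, the component of the left side in $\H_{\{1,2,3\}}$ is
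$$\bigl(s_0(z_2f)-z_2s_0(f)\bigr)(z_1-z_2)^2\,c\,.$$
No non-zero polynomial in $z_1,z_2$ kills $c$, so $s_0$ commutes with $z_2$. By the symmetry $i\mapsto3-i$, it also commutes with $z_1$. Thus $s_0$ is multiplication by an idempotent of $\Q[z_1,z_2]$. This is impossible, since its image is a proper non-zero ideal. $\blacksquare$

\section{Some open questions}

We have treated smooth algebras with potential, the setting of \cite{KS}, and not general $3$-dimensional Calabi-Yau categories. The argument of Section 4.2 uses only the PBW isomorphism, the estimates \eqref{perv} and the derivation $\partial$, so it applies wherever these are available.

Our algebras live in the homotopy category of motives. We do not construct the $A_\infty$-enhancement expected in \cite[Section 3.5]{KS}. It would be interesting to know whether the filtration $F$ lifts to it.

Finally, Theorem \ref{diagonal} concerns Lie subalgebras stable under the tautological classes. The algebra $\H$ can be an enveloping algebra without having such a subalgebra, as happens for the quiver with two loops and zero potential. We do not know a criterion covering all such cases.

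\end{document}
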